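\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,bm,enumitem}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\HH}{\mathrm H}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\subh}[2]{\medskip\noindent #1)\ \textit{#2}\par\nopagebreak\smallskip}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Spec}{Spec}
\setlist[itemize]{leftmargin=25pt}

\theoremstyle{plain}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
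\theoremstyle{definition}
\newtheorem{nota}[theorem]{Notations/Remarks}
\newtheorem{facts}[theorem]{Notations/Facts}
\newtheorem{recipe}[theorem]{Recipe}

\begin{document}

\title[Field axioms of optimal quantifier complexity]
{Distinguishing every finitely generated field\\ by an axiom of optimal quantifier complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finitely generated field $K$, of any characteristic, is characterized among
the finitely generated fields by the conjunction of an $\exists\forall$ sentence
and a $\forall\exists$ sentence. This is best possible in each characteristic and
each Kronecker dimension $\geqslant2$. For global fields a $\forall\exists$ sentence
suffices. The main step is to construct a $K$-scheme of finite type which has no
$K$-point, but has a point over every proper finite extension of $K$.
Resolution of singularities is not assumed.
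\end{abstract}

\maketitle

\section{Introduction}

A sentence in the language of rings is called $\exists\forall$ if it is equivalent
to one made of a block of existential quantifiers, a block of universal
quantifiers, and a quantifier-free formula. The negations of these are the
$\forall\exists$ sentences. Each of the two classes is closed under conjunction and
disjunction. We say that a sentence \textsf{characterizes} a finitely generated
field $K$ if, up to isomorphism, $K$ is the only finitely generated field in which it
holds. The \textsf{Kronecker dimension} $\dim(K)$ is the absolute transcendence
degree $\td(K)$ if $\chr(K)>0$, and is $\td(K)+1$ if $\chr(K)=0$.

The strong form of the Elementary Equivalence vs Isomorphism Problem asks for a
characterizing sentence for each $K$. \textsc{Rumely}~\cite{Ru} solved it within
the class of global fields. After work of \textsc{Pop}~\cite{P1},
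\textsc{Poonen}~\cite{Po1} and \textsc{Scanlon}~\cite{Sc}, it was solved by
\textsc{Pop} for $\dim(K)\leqslant2$ in~\cite{P2}, and for $\chr(K)\neq2$
in~\cite{P3}. \textsc{Dittmann--Pop}~\cite{DP} also cover characteristic two,
assuming resolution of singularities if $\dim(K)>3$. These proofs first define
the geometric prime divisors of $K$, and then quantify over them. The question of
the complexity of the resulting formulae is raised in both \cite{P3} and~\cite{DP}.
We determine how much alternation of quantifiers a characterizing sentence needs,
with no hypothesis on the characteristic.

\begin{maintheo}
Let $K$ be a finitely generated field, and $d=\dim(K)$.
\begin{itemize}
\item[\rm1)] There is an $\exists\forall$ sentence $\sigma_K$, true in $K$, such that
every field satisfying $\sigma_K$ has a relatively algebraically closed subfield
isomorphic to $K$. There is a $\forall\exists$ sentence $\delta_d$, depending only
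on $d$ and $\chr(K)$, such that for every finitely generated field~$L$:
\[
\sigma_K\wedge\delta_d\ \text{ holds in }L\quad\Longleftrightarrow\quad L\cong K.
\]
\item[\rm2)] If $d\leqslant1$, then a $\forall\exists$ sentence characterizes $K$.
\item[\rm3)] If $d\geqslant1$, then no $\exists\forall$ sentence characterizes $K$.
If $K=K_0(t)$ is a rational function field over an infinite field $K_0$, then no
$\forall\exists$ sentence does, and neither does a disjunction of an
$\exists\forall$ sentence and a $\forall\exists$ sentence.
\end{itemize}
\end{maintheo}

Thus 1) and 2) are optimal for every characteristic and every $d\geqslant1$.
In particular, the $\exists\forall$ theory of a finitely generated field determines
its isomorphism type, whereas the existential theory does not. Note also that the first
assertion of~1) concerns arbitrary fields. Hence $\sigma_K$ alone singles out $K$
among all fields of dimension $\leqslant d$, finitely generated or not.

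The Main Theorem is deduced in Section~5 from the following diophantine statement,
whose proof takes up Sections~2--4.

\begin{theorem}\label{thmX}
For every finitely generated field $K$ there is an affine $K$-scheme $X$ of finite
type such that $X(K)=\varnothing$, and $X(L)\neq\varnothing$ for every finite
extension $L\neq K$ of $K$.
\end{theorem}

\begin{corollary}\label{corroot}
Over any finitely generated field, the monic polynomials of a given degree which
have no root form a diophantine set.
\end{corollary}

The closest earlier result is due to \textsc{Dittmann}~\cite{Di}. For a global
field $K$ he gives an existential criterion which separates $K$ from its extensions of
one fixed degree, and he obtains Corollary~\ref{corroot} for global fields. In
Theorem~\ref{thmX}, a single scheme serves for all degrees, and $\dim(K)$ is arbitrary.

We add three remarks.

First, the plan of the proof. For a global field we fix one prime. In a proper
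extension, this prime either has several prolongations, which the reciprocity law for
quaternion algebras detects, or has local degree $>1$, which is detected locally.
In higher dimension we apply this criterion to the residue fields at a suitable
closed point. This requires an existential test for integrality at the point, and
that test comes from Kato's local-global principles. In characteristic $p$ we prove
the one vanishing statement that we need directly, using alterations.

Second, the sources of the tools. Pfister forms and Kato's principles were brought
to this problem by \textsc{Pop}~\cite{P1,P2}. For existential definitions of
valuations on curves over global fields, see
\textsc{Becher--Daans--Dittmann}~\cite{BDD}. The use of traces of quaternions and of
reciprocity follows \cite{Po2,Ko,Di}. Producing constants from elliptic curves goes
back to \cite{De,KR,Po1}, and reaching $p$-power exponents through Artin--Schreier
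equations to~\cite{Ph}. Passing from $\Z/p$ to $\Z/p^n$ in order to absorb the
degree of an alteration is modeled on~\cite{Ja}.

Third, the limits of the result. The lengths of our quantifier blocks depend
on~$K$. And for $d\geqslant2$, we do not determine which individual fields, if any,
are characterized by a $\forall\exists$ sentence alone.

\section{Local-global principles}

\subh{A}{Notations and general facts}

An existential formula with parameters in a field $k$ is equivalent, simultaneously
in all fields containing $k$, to the solvability of a system of polynomial equations
over $k$. If it holds in a field, it holds in every extension. A formula containing
fractions is understood to assert that the denominators are non-zero.

A \textsf{prime} of a global field $l$ is a non-archimedean place $\fq$. We write
$v_\fq$, $\fm_\fq\subset\cO_\fq\subset l$, $\F_\fq$ and $l_\fq$ for its normalized
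valuation, valuation ideal and ring, residue field, and completion. For the theorems
of Hilbert, Chebotarev, Bertini--Noether and Lang--Weil, see e.g.~\cite{FJ}.

In characteristic $\neq2$, set $\pf{a_1,\dots,a_r}=\bigotimes_i\langle1,-a_i\rangle$.
For non-zero $a_i$, this form is isotropic over a field $M$ iff
$(a_1)\cup\dots\cup(a_r)=0$ in $\HH^r(M,\Z/2)$, by the Milnor Conjecture~\cite{OVV}.
In characteristic $p$, for $\bm\pi\in(M^\times)^r$ we set
\[
\cA_{\bm\pi}(M):=\Big\{\,y_0^p-y_0+\sum_{I\neq0}y_I^p\,\bm\pi^I\ \Big|\ y_I\in M\Big\},
\qquad I\in\{0,\dots,p-1\}^r .
\]

\begin{lemma}\label{local}
Let $w$ be a valuation of $M$ with finite residue field $\F$.
\begin{itemize}
\item[\rm1)] Let $\chr(\F)\neq2$, let $a$ be a unit whose residue is a non-square, and let
the $w(\pi_i)$ be independent in $wM/2$. Then $\pf{a,\pi_1,\dots,\pi_r}$ is anisotropic.
\item[\rm2)] Let $\chr(M)=p$, and let the $w(\pi_i)$ be independent in $wM/p$.
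Then the residue of any $z\in\cA_{\bm\pi}(M)\cap\cO_w$ has trace zero in $\F_p$.
\end{itemize}
\end{lemma}

\begin{proof}
To 1): For $(x,y)\neq(0,0)$ one has $w(x^2-ay^2)\in2\,wM$. So the non-zero terms of a sum
$\sum_I\pm\bm\pi^I(x_I^2-ay_I^2)$ have distinct values.

To 2): The non-zero terms $y_I^p\bm\pi^I$, including the one with $I=0$, have distinct
values. If the least of these values is negative, then it is less than $w(y_0)$,
and $w(z)<0$. Hence all terms are integral, those with $I\neq0$ have positive value,
and $z\equiv y_0^p-y_0$.
\end{proof}

\subh{B}{Global fields}

We use the Hasse--Brauer--Noether theorem freely. In particular, a central simple
algebra over a global field which is ramified at no more than one place is split. For a
central simple algebra $A$, let $T(A)$ be the set of differences of two reduced traces
of elements of reduced norm one. This set is existentially definable, uniformly in the
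structure constants of $A$.

\begin{theorem}[{\cite[Proposition~2.9]{Di}}]\label{traces}
Let $A$ have prime degree over a global field $l$, and be split at all real places.
Then $T(A)=\bigcap_\fq\cO_\fq$, where $\fq$ runs over the primes at which $A$ is
ramified. The empty intersection is $l$.
\end{theorem}

For $b(1+4a)\neq0$, let $[a,b)$ be the quaternion algebra given by $i^2-i=a$, $j^2=b$,
$ji=(1-i)j$, and set $T(a,b):=T\big([a,b)\big)$. Suppose that $a$ and $1/(1+4a)$ are
$\fq$-integral. Then $[a,b)$ is ramified at $\fq$ iff $U^2-U-a$ is irreducible modulo $\fq$
and $v_\fq(b)$ is odd.

\begin{lemma}\label{normal}
Let $\Delta$ be a finite set of primes of $l$, of even cardinality. For $\fq\in\Delta$, let
$b_\fq$ be a uniformizer, and let $a_\fq\in\cO_\fq$ be such that $U^2-U-a_\fq$ is
irreducible modulo~$\fq$. Then there are $a,b\in l$, arbitrarily close to $a_\fq,b_\fq$
at each $\fq\in\Delta$, such that $[a,b)$ is ramified exactly at~$\Delta$.
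\end{lemma}

\begin{proof}
If $\Delta=\varnothing$, take $[0,1)$. Otherwise choose $a$ by weak approximation. The
field $l(i)$, $i^2-i=a$, splits the quaternion algebra ramified exactly at $\Delta$,
so that algebra has the form $[a,b)$. For $\fq\in\Delta$, the quotient $b_\fq/b$ has even value, hence
is a local norm from $l(i)$. Now use weak approximation in $l(i)$ to multiply $b$ by a suitable
global norm.
\end{proof}

\subh{C}{Characteristic zero}

\begin{proposition}\label{lgp}
Let $L$ be finitely generated over a number field $k$, with $d=\dim(L)\geqslant2$.
Let $\beta\in\HH^2(k,\Z/2)$ be ramified only at a set $\Delta$ of non-dyadic primes.
Suppose that $\alpha=(a_0)\cup\dots\cup(a_d)\in\HH^{d+1}(L,\Z/2)$ is a non-zero multiple
of $\beta$ under the cup product. Then $L$ has a valuation $w$ such that $wL\cong\Z^d$,
the values $w(a_i)$ span $wL/2$, and $\cO_w\cap k=\cO_\fq$ for some $\fq\in\Delta$.
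\end{proposition}

\begin{proof}
Let $l$ be the algebraic closure of $k$ in $L$. By \textsc{Jannsen}~\cite[Theorem~0.4]{Ja},
$\alpha$ stays non-zero over the compositum of $L$ with some completion of $l$. Then
$\beta$ is non-zero over that completion, so the corresponding place lies above $\Delta$.

Next let $F$ be a finite field of odd characteristic or a non-dyadic $p$-adic field. Let
$\cO$ be $F$, respectively its ring of integers. Let $M|F$ be finitely generated,
and $r=\td(M|F)+\dim(\cO)$.

\smallskip\noindent
\textit{Claim.} A non-zero class in $\HH^{r+1}(M,\Z/2)$ stays non-zero over the
henselization at some valuation $w$ with finite residue field, $wM\cong\Z^r$, and
$\cO\subset\cO_w$.
\smallskip

This is trivial for $r=0$, so let $r>0$. The conclusion descends along finite extensions
of $M$, and the class survives in extensions of odd degree. By \textsc{Gabber}'s
prime-to-$2$ alterations \cite[Expos\'e~X, Theorems~2.1, 2.4]{ILO}, we may thus assume that $M$
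has a regular model which is projective and flat over $\cO$. By
\textsc{Kerz--Saito}~\cite[Theorem~8.1]{KS}, the class has a non-zero residue at some
point of codimension one of this model. Apply the Claim inductively to that residue, and
compose the two valuations.

The Claim yields a valuation $w$ of $L$ above $\Delta$, with finite residue field and
$wL\cong\Z^d$, such that $\alpha\neq0$ over the henselization. There the cup product of two
classes of units is zero, and $(x)\cup(x)=(-1)\cup(x)$. So $\alpha$ would vanish there if the
$w(a_i)$ spanned a subspace of dimension $\leqslant d-1$.
\end{proof}

\subh{D}{Characteristic $p$}

\begin{facts}\label{dRW}
Let $\nu_n(r)=W_n\Omega^r_{\log}$ be the logarithmic de Rham--Witt sheaf for the \'etale
topology. Let $M$ be a finitely generated field of characteristic $p$, and $V$ be a smooth
connected variety of dimension $d$ over a finite field.
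\begin{itemize}
\item[1)] One has $K^{\rm M}_r(M)/p^n=\HH^0\big(M,\nu_n(r)\big)$, by \cite[\S2]{BK}.
This group is zero if $r>\td(M)$. The norm of Milnor K-theory induces corestriction
maps, see \cite[\S0]{JSS}. Hence for $M'|M$ finite, the kernel of
$\HH^1\big(M,\nu_n(r)\big)\to\HH^1\big(M',\nu_n(r)\big)$ is killed by $[M':M]$.
\item[2)] There is an exact sequence $0\to\nu_1(r)\to\nu_n(r)\to\nu_{n-1}(r)\to0$, and the
composite $\nu_n(r)\to\nu_1(r)\to\nu_n(r)$ is multiplication by $p^{n-1}$, see \cite[\S1]{CSS}.
By~1), the map $\HH^1\big(M,\nu_1(r)\big)\to\HH^1\big(M,\nu_n(r)\big)$ is injective.
\item[3)] Let $\bm\pi$ be a $p$-basis of $M$ with $r$ elements. The group
$\HH^1\big(M,\nu_1(r)\big)$ is the cokernel of
$C^{-1}-1:\Omega_M^r\to\Omega_M^r/{\rm d}\Omega_M^{r-1}$, hence equals $M/\cA_{\bm\pi}(M)$.
Here $z\in M$ corresponds to the product of its Artin--Schreier character with the symbol $\{\bm\pi\}$.
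\item[4)] $\HH^0\big(V,\nu_n(d)\big)$ consists of the classes in $K^{\rm M}_d/p^n$ of the function
field whose tame symbols vanish at all points of codimension one, by \cite{GS}.
\item[5)] For a smooth divisor $H\subset V$, purity in top degree \cite{Mo,JSS} gives an exact sequence,
compatible with restriction to open subsets,
\[
\HH^1\big(V,\nu_n(d)\big)\to\HH^1\big(V\setminus H,\nu_n(d)\big)\to\HH^1\big(H,\nu_n(d-1)\big).
\]
\item[6)] If $V$ is projective and $d\geqslant2$, the order of $\HH^1\big(V,\nu_n(d)\big)$ is
bounded independently of~$n$. Indeed, this group is dual to $\HH^d(V,\Z/p^n)$, by \cite[\S1]{Mi}.
The $\Z_p$-modules $\HH^j(\overline V,\Z_p)$ are finitely generated, and for $j\geqslant1$
Frobenius has no eigenvalue $1$ on them, by \cite{KM}. Use this for $j=d-1,d$ in the
Hochschild--Serre sequence.
\item[7)] If $V$ is a projective surface with function field $M$, then a class in
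$\HH^1\big(M,\nu_n(2)\big)$ with zero residue at all points of codimension one is zero,
by \textsc{Kato}~\cite[Theorem~0.7]{Ka}.
\end{itemize}
\end{facts}

\section{Applications of the local-global principles}

\subh{A}{A criterion for global fields}

\begin{nota}\label{notaglobal}
Let $k$ be a global field, $\fp\neq\fp'$ be primes of $k$, and $q=|\F_\fp|$.
\begin{itemize}
\item[1)] By Lemma~\ref{normal}, choose $c,\varpi\in k$ such that $[c,\varpi)$ is ramified exactly
at $\fp,\fp'$, and such that at both primes $\varpi$ is a uniformizer and $U^2-U-c$ has irreducible reduction.
\item[2)] Choose $\theta\in k^\times$ such that $\fp$ is the only prime at which $\theta$ has
positive value. This is possible by finiteness of the class number, respectively by Riemann--Roch.
\item[3)] For $l|k$ finite and $y\in l$, let $\Sigma(l,y)$ be the set of primes $\fq|\fp$ of $l$
with $y\in\fm_\fq$, and set
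\[
n(l,y):=\sum_{\fq\in\Sigma(l,y)}[\,l_\fq:k_\fp].
\]
\end{itemize}
\end{nota}

\begin{proposition}\label{global}
There is an existential formula $\Gamma(y)$ over $k$ such that for every finite extension
$l|k$ and every $y\in l$:
\[
\Gamma(y)\ \text{ holds in }l\quad\Longleftrightarrow\quad n(l,y)\neq1 .
\]
\end{proposition}

\begin{proof}
Write $\Sigma=\Sigma(l,y)$. Let $P(a,b)$ be the existential condition
\[
b(1+4a)\neq0\quad\text{and}\quad
5,\ a,\ \frac1{1+4a},\ b,\ \frac\theta b,\ \frac yb\ \in\ T(a,b).
\]
It implies that $[a,b)$ is unramified outside $\Sigma$. Indeed, a ramified real place would map $T(a,b)$
into $[-4,4]$. At a ramified prime $\fq$, all the listed elements are integral. So $v_\fq(b)$ is
odd and positive, and therefore $\theta,y\in\fm_\fq$.

Consider the following rational functions, the first of which is a variant of Kochen's operator:
\[
D_0(x)=\varpi\Big(x^q-x-\frac1{x^q-x}\Big)^2,\qquad
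D(a,b)=1+\varpi\Big(\frac{a-c}{\varpi}\Big)^3+\varpi^2\Big(\frac{b-\varpi}{\varpi^2}\Big)^3 .
\]
For a prime $\fq|\fp$ of $l$ one has:
\begin{itemize}
\item[a)] If $l_\fq=k_\fp$, then $v_\fq(x^q-x)\neq0$ for all $x$, so $D_0(x)$ is never $\fq$-integral.
\item[b)] If $l_\fq\neq k_\fp$, then $D_0(x)$ is $\fq$-integral for a non-empty open set of $x$.
If $\F_\fq\neq\F_\fp$, take units with residue outside $\F_\fp$. If $v_\fq(\varpi)\geqslant2$,
take uniformizers.
\item[c)] If $l_\fq=k_\fp$, then the non-zero terms of $D(a,b)$ have distinct values modulo $3$.
So $D(a,b)$ is $\fq$-integral iff $v_\fq(a-c)\geqslant1$ and $v_\fq(b-\varpi)\geqslant2$.
In that case $[a,b)$ is ramified at $\fq$.
\end{itemize}
Let $I=T(c,\varpi)$, formed over $l$. The formula $\Gamma(y)$ asserts that there are
$x,a_1,b_1,a_2,b_2$ and $r_0,r_1,r_2$ such that $P(a_1,b_1)$ and $P(a_2,b_2)$ hold and, with
$D_0=D_0(x)$ and $D_i=D(a_i,b_i)$,
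\[
r_0D_0,\ r_1D_1,\ r_2D_2\in I,\qquad 1-r_0-r_1-r_2\in\theta I+yI.
\tag{$*$}
\]

To $\Rightarrow$: Suppose that $n(l,y)=1$, so that $\Sigma=\{\fq\}$ and $l_\fq=k_\fp$.
Each $[a_i,b_i)$ is ramified at most at $\fq$, hence is split. By a) and c), all three $D_i$
have negative value at $\fq$. Since $I\subset\cO_\fq$, condition $(*)$ gives $r_i\in\fm_\fq$, and then
$1\in\fm_\fq$, a contradiction.

To $\Leftarrow$: If $|\Sigma|\geqslant2$, write $\Sigma=\Delta_1\cup\Delta_2$ with $|\Delta_1|$ and
$|\Delta_2|$ even. Otherwise take $\Delta_1=\Delta_2=\varnothing$. Since $n(l,y)\neq1$, in both cases
every $\fq\in\Sigma$ with $l_\fq=k_\fp$ lies in some $\Delta_i$. Choose $(a_i,b_i)$ for $\Delta_i$ by
Lemma~\ref{normal}, close to $(c,\varpi)$ at the primes with $l_\fq=k_\fp$. Then $P(a_i,b_i)$ holds by
Theorem~\ref{traces}. By b) and weak approximation, choose $x$ such that $D_0(x)$ is defined, and is
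integral at all $\fq\in\Sigma$ with $l_\fq\neq k_\fp$. We obtain a partition
$\Sigma=\Sigma_0\sqcup\Sigma_1\sqcup\Sigma_2$ such that $D_i$ is integral on $\Sigma_i$.

Let $\Lambda$ be the set of primes of $l$ above $\fp$ and $\fp'$. By Theorem~\ref{traces}, $I$ contains
the semi-local ring $\cO_\Lambda=\bigcap_{\fq\in\Lambda}\cO_\fq$. Choose $r_i$ very close to $1$ on $\Sigma_i$,
and very close to $0$ on $\Lambda\setminus\Sigma_i$. Then $r_iD_i\in\cO_\Lambda$. The element
$1-r_0-r_1-r_2$ is very small on $\Sigma$. It is integral at each prime in $\Lambda\setminus\Sigma$, and at such a prime
$\theta$ or $y$ has value $\leqslant0$. So it lies in $\theta\cO_\Lambda+y\cO_\Lambda$.
\end{proof}

Since $n(l,0)=[\,l:k]$, the sentence $\Gamma(0)$ proves Theorem~\ref{thmX} for global fields.

\subh{B}{Vanishing of a symbol in characteristic $p$}

Let $L$ be finitely generated of characteristic $p$ with $d=\td(L)\geqslant2$, and let $\bm\pi$ be a
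separating transcendence basis of $L|\F_p$. Call a valuation $w$ of $L$, or of a finite extension of $L$,
\textsf{monomial} if it is non-trivial and
$w(\sum_Ia_I\bm\pi^I)=\min_{a_I\neq0}w(\bm\pi^I)$ on $\F_p[\bm\pi]$.

\begin{keylemma}\label{key}
Let $\lambda\in L$ be algebraic over $\F_p$, and let $x\in L$ have positive value at every monomial
valuation. Then there is $q=p^m$, $m\geqslant1$, such that
\[
\lambda\,\frac{x^q-x}{1+x^q-x}\ \in\ \cA_{\bm\pi}(L).
\]
\end{keylemma}

\begin{proof}
We may assume $x\neq0$. Then $x$ is transcendental over $\F:=\F_p(\lambda)$. We view $x$ as the
coordinate on $\PP^1=\PP^1_\F$. Let $\xi_n$ be the symbol $\{\bm\pi\}$ in $K^{\rm M}_d/p^n$.

\smallskip
\underline{Step 1}. \textit{Let $V$ be a smooth $\F$-variety whose function field is finite over $L$, and on
which $x$ is a morphism to $\PP^1$. Then $\xi_n$ is a section of $\nu_n(d)$ over $V\setminus x^{-1}(0)$.}

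Let $w$ be the valuation of a prime divisor on $V\setminus x^{-1}(0)$. It is not monomial. By
Facts~\ref{dRW},~4), we must show that the tame symbol $\partial_w\xi_n$ is zero. Replacing $\bm\pi$ by
another basis $\pi'_1,\dots,\pi'_d$ of the group of Laurent monomials in $\bm\pi$ changes $\xi_n$ at most by a sign.
Choose this basis with $w(\pi_i')=0$ for $i>1$. Then $\partial_w\xi_n$ is $\pm w(\pi_1')$ times the symbol of the
residues of $\pi'_2,\dots,\pi'_d$. Since $w$ is not monomial, either $w(\pi_1')=0$, or these $d-1$ residues
are algebraically dependent. In the second case their symbol vanishes by Facts~\ref{dRW},~1).

\smallskip
\underline{Step 2}. \textit{Choice of $q$ and of two models.}

Apply \textsc{de Jong}'s theorem \cite[4.1, 4.2]{dJ} to $L|\F(x)$, and spread out. This gives a
dense open subset $B\subset\PP^1\setminus\{0,\infty\}$, a smooth curve $C$ finite over $B$, and a smooth
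projective morphism $V_1\to C$, where $V_1$ is integral with function field finite over $L$.
Choose $q$ such that all geometric points of $\mathbb A^1\setminus B$ lie in $\F_q$. Then the zero set $Z$ of
$1+x^q-x$ is contained in $B$. Its reduced preimage $H\subset V_1$ is a union of fibers of $V_1\to C$.
Hence $H$ is smooth and projective, of pure dimension $d-1$.

Choose a projective compactification $\overline V_1$ of $V_1$ on which $x$ is a morphism. Since $V_1\to B$ is
proper, $V_1$ is the full preimage of $B$. By de Jong's theorem again, there is an alteration
$V_2\to\overline V_1$ with $V_2$ smooth and projective. If $d=2$, we take for $V_2$ a desingularization of the
surface $\overline V_1$ which contains $V_1$. The variety $V_2$ is covered by the open sets
\[
U'=x^{-1}(\PP^1\setminus Z),\qquad U''=x^{-1}(B).
\]

\underline{Step 3}. \textit{A class on $U'$.}

Let $\psi_n\in\HH^1(\PP^1\setminus Z,\Z/p^n)$ be the Artin--Schreier--Witt character of the Witt vector
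$(z,0,\dots,0)$, where $z=\lambda(x^q-x)/(1+x^q-x)$. By Step~1, the class $\alpha_n:=\psi_n\cup\xi_n$ in
$\HH^1\big(\,\cdot\,,\nu_n(d)\big)$ is defined on $V_1\setminus H$ and on $U'\setminus x^{-1}(0)$, compatibly with
pull-back to $U'\cap U''$.

Since $z$ vanishes at $x=0$, the restriction of $\psi_n$ to $x^{-1}(0)$ is zero. So $\psi_n$ comes from
$\HH^1(U',j_!\,\Z/p^n)$, where $j$ is the inclusion of $U'\setminus x^{-1}(0)$ in $U'$. The section $\xi_n$ defines
a map of sheaves $j_!\,\Z/p^n\to\nu_n(d)$ on $U'$. Therefore $\alpha_n$ extends to a class $\alpha_n'$ on $U'$.

\smallskip
\underline{Step 4}. \textit{There is $N\geqslant1$ such that $N\alpha_n=0$ in $\HH^1\big(L,\nu_n(d)\big)$ for all $n$.}

Let $d\geqslant3$. By Facts~\ref{dRW},~6), some $N_1\geqslant1$ kills $\HH^1\big(H,\nu_n(d-1)\big)$ for all $n$.
By~5), $N_1\alpha_n$ extends to $V_1$. The pull-back of this extension to $U''$ agrees with $N_1\alpha_n'$ on
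$U'\cap U''$. By the Mayer--Vietoris sequence, both come from a class on $V_2$. By~6) again, that class
is killed by an integer $N_2\geqslant1$ independent of $n$. So $N_1N_2\alpha_n$ vanishes over the function field
of $V_2$, and we conclude by~1).

Let $d=2$. The Brauer group of a smooth projective curve over a finite field is zero, so
$\HH^1\big(H,\nu_n(1)\big)={\rm Pic}(H)/p^n$. Each class in this group dies on a dense open subset of $H$.
By~5), $\alpha_n$ extends to the complement of finitely many closed points in $V_1$. Gluing with $\alpha'_n$ as before, we see
that it extends to the complement of finitely many closed points in $V_2$. We conclude by 7) and~1).

\smallskip
Finally, choose $n$ such that $p^n\nmid N$. Then $p^{n-1}\alpha_n=0$ over $L$. By Facts~\ref{dRW},~2), this class is the
image of $\alpha_1$ under an injective map. Thus $\alpha_1=0$ over $L$, which by~3) means that $z\in\cA_{\bm\pi}(L)$.
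\end{proof}

\section{Existential detection of proper extensions}

In this section we prove Theorem~\ref{thmX}. For $K=\F_q$, use the sentence $\exists x\,(x^q\neq x)$.
Global fields were treated above. So let $d=\dim(K)\geqslant2$, and set $e=d-1$.

We may replace $K$ by a finite separable extension $K'$. Indeed, let $X'$ be a scheme as required for $K'$. Let $X$ be
the disjoint union of the Weil restriction of $X'$ to $K$ and of the finitely many $\Spec M$ with
$K\subsetneq M\subset K'$. Then $X(K)=\varnothing$. A proper finite extension $L|K$ is either
$K$-isomorphic to some $M$, or else $L\otimes_KK'$ is a product of proper extensions of $K'$.
In both cases $X(L)\neq\varnothing$.

\begin{nota}\label{notaK}
We may thus assume that $K$ is finite Galois over $k_0(\bm t)$, where $\bm t=(t_1,\dots,t_e)$ are variables and
$k_0$ is $\Q$ or $\F_p(t_0)$.
\begin{itemize}
\item[1)] Let $k$ be the algebraic closure of $k_0$ in $K$. Then $K|k$ is regular, and $K|k(\bm t)$ is Galois. Write
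$K=k(\bm t,u)$, where the monic minimal polynomial $f(\bm t,U)$ of $u$ lies in $k[\bm t,U]$. It is absolutely irreducible.
\item[2)] By Bertini--Noether and Lang--Weil, for almost all primes $\fp$ of $k$ the polynomial $f$ is $\fp$-integral, and there is
$\bm\tau\in\cO_\fp^e$ such that $f(\bm\tau,U)$ is separable modulo $\fp$ and has a root in $\F_\fp$. Since
$K|k(\bm t)$ is Galois, it then splits over $\F_\fp$, again for almost all $\fp$.
\item[3)] Fix such a $\fp$, and the data of Notations/Remarks~\ref{notaglobal}. In characteristic $0$, take $\fp,\fp'$
non-dyadic. In characteristic $p$, take $\fp$ of degree prime to $p$ over the constant field of~$k$, and fix a constant
$\lambda\in k$ whose trace from $\F_\fp$ to $\F_p$ is non-zero.
\item[4)] After a translation of $\bm t$ we have $\bm\tau=\bm0$. Let $\rho_1,\dots,\rho_N\in\cO_\fp$ represent the roots of
$f(\bm0,U)$ modulo $\fp$. For $\bm\gamma\in\fm_\fp^{\,e}$, where the exponent denotes a cartesian power, Hensel's Lemma gives
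$f(\bm\gamma,U)=\prod_j(U-\eta_j)$ with $\eta_j\in k_\fp$ and $\eta_j\equiv\rho_j$.
\item[5)] Let $\bm\gamma\in\fm_\fp^{\,e}$, let $l|k$ be finite, and let $\eta\in l$ be a root of $f(\bm\gamma,U)$. The primes of $k(\eta)$
above $\fp$ correspond to those $\eta_i$ which are conjugate to $\eta$ over $k$. Hence
\[
n(l,\eta-\rho_j)=\begin{cases}[\,l:k(\eta)]&\text{if $\eta$ is conjugate to $\eta_j$,}\\ 0&\text{otherwise.}\end{cases}
\]
\end{itemize}
\end{nota}

\subh{A}{Existentially definable sets of constants}

\begin{lemma}\label{const}
There are existential formulae over $k$ which define in $K$ subsets $S\subset k$ and $S'\subset\fm_\fp$ such that:
\begin{itemize}
\item[\rm1)] For each finite set of primes of $k$, the set $S$ has non-zero elements of arbitrarily large value at all of them.
\item[\rm2)] For all primes $\fq$ of $k$ outside a set of Dirichlet density zero, each element of $\F_\fq^\times$ is the residue of an element
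of $S'\cap\cO_\fq$.
\end{itemize}
\end{lemma}

\begin{proof}
We first find an elliptic curve $E$ over $k$ with $E(K)=E(k)$, and with a point $Q\in E(k)$ of infinite order.
The Albanese variety of $K\overline k\,|\,\overline k$ has finitely many elliptic quotients up to isogeny. Choose a prime of $k$ above
which all of them have potentially good reduction. Let $E_0$ be an elliptic curve over $k$ whose $j$-invariant has a pole at that
prime. For every twist $E$ of $E_0$, each rational map from a $k$-model of $K$ to $E$ is constant, that is, $E(K)=E(k)$.
A point $Q\in E_0(\overline k)$ with $x(Q)\in k$ of large height has infinite order. It is either $k$-rational, or separable quadratic and conjugate
to $-Q$. So it gives a $k$-point of infinite order on a twist $E$.

Let $S_0$ consist of the $x$-coordinates of $E(K)\setminus\{O\}$, together with $0,1$ and finitely many generators of a
Dedekind ring with fraction field $k$. For a subset $A$ of a field, let $A^{(0)}=A$, and let $A^{(i+1)}$ be the set of sums,
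differences, products and quotients of two elements of $A^{(i)}$. Define
\[
S:=S_0^{(15)},\qquad S':=\Big\{\frac{\varpi^2}{x^2-xy-cy^2+\varpi}\ \Big|\ x,y\in S\Big\}.
\]
The non-zero values of $x^2-xy-cy^2$ have even $\fp$-adic value, so $S'\subset\fm_\fp$.

To 1): Each group $E(k_\fq)$ is profinite. So $n!\,Q$ tends to $O$, and $1/x(n!\,Q)\in S$ tends to $0$, at every prime $\fq$.

To 2): We ignore finitely many primes throughout. Let $n_\fq$ be the order of $Q$ modulo $\fq$. The height of $x(nQ)$ is $O(n^2)$,
so there are $O(n^2)$ primes with $n_\fq=n$. Hence the sum of $1/|\F_\fq|$ over the primes with $n_\fq^4<|\F_\fq|$ converges,
and these primes have density zero. For any other $\fq$, let $A\subset\F_\fq$ be the image of $S_0\cap\cO_\fq$. It generates the ring $\F_\fq$, and
$|A|\geqslant(n_\fq-1)/2\geqslant|\F_\fq|^{1/5}$.

We now use an argument familiar from sum-product estimates, cf.~\cite{BKT}. Let $A^*\subset A^{(2)}$ be the set of quotients of two
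differences of elements of $A$. It contains $A$. If it is closed under sums and products, then $A^*=\F_\fq$. Otherwise there is
$\zeta\in A^{(3)}\setminus A^*$, and $(x,y)\mapsto x+\zeta y$ maps $A\times A$ injectively to $A^{(5)}$. Thus $A^{(5)}=\F_\fq$ or
$|A^{(5)}|\geqslant|A|^2$. Applying this three times gives $A^{(15)}=\F_\fq$. So $S\cap\cO_\fq$ maps onto $\F_\fq$. Assertion 2) follows,
because a non-degenerate binary quadratic form over $\F_\fq$ takes all values.
\end{proof}

\subh{B}{An existential test for integrality}

For a tuple $\bm\gamma=(\gamma_1,\dots,\gamma_e)$, set $s_0=\varpi$ and $s_i=t_i-\gamma_i$ for $1\leqslant i\leqslant e$. Further set
\[
h_i=s_i(1-s_i),\qquad \pi_i=s_i/(1-s_i),\qquad\bm\pi=(\pi_0,\dots,\pi_e).
\]
In extension fields $M$ of $K$, consider the following existential condition $C_{\bm\gamma}(x)$.
\begin{itemize}
\item[-] In characteristic $0$: The form $\pf{1+4c,\,h_1,\dots,h_e,\,1-\varpi h_1x^2}$ has a non-trivial zero.
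\item[-] In characteristic $p$: There is $y\in M$ such that
\[
\frac{\lambda x_2}{1+x_2}\in\cA_{\bm\pi}(M),\quad\text{where}\quad x_1=h_0\cdots h_e\,x^{pd},\quad x_2=(x_1+y^p-y)^p-x_1 .
\]
\end{itemize}
Let $B_{\bm\gamma}(M)$ be the set of $x\in M$ such that $C_{\bm\gamma}(\varepsilon x)$ holds for some $\varepsilon\neq0$ satisfying the
formula for $S$. This set is existentially definable, uniformly in $\bm\gamma$ and $M$.

\begin{proposition}\label{sound}
Let $\bm\gamma\in\fm_\fp^{\,e}$ and $1\leqslant j\leqslant N$. There is a valuation $v$, trivial on $k$, on an extension field of $K$,
with the following properties. Its residue field is purely transcendental over $k(\eta_j)$, the residue of $(\bm t,u)$ is
$(\bm\gamma,\eta_j)$, and $B_{\bm\gamma}(K)\subset\cO_v$.
\end{proposition}

\begin{proof}
Let $l=k(\eta_j)\subset k_\fp$. Since $\eta_j$ is a simple root of $f(\bm\gamma,U)$, the field $K$ embeds over $k(\bm t)$ in the fraction
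field $M$ of $l[[s_1,\dots,s_e]]$, in such a way that $u$ has constant term $\eta_j$. Let $v$ be the order of vanishing at the origin. Its
residue field is $l(s_2/s_1,\dots,s_e/s_1)$. Compose $v$ with the lexicographic valuation defined by these $e-1$ variables, and then with the
prime of $l$ induced by $k_\fp$. We get a valuation $w$ of $M$ with residue field $\F_\fp$, such that $w(s_0),\dots,w(s_e)$ are positive and form
a basis of $wM$. Note that $w(h_i)=w(\pi_i)=w(s_i)$.

Since $S\subset k$, it suffices to show that $C_{\bm\gamma}(x)$ fails in $M$ whenever $v(x)<0$.

In characteristic $0$, one has $v(\varpi h_1x^2)=1+2v(x)<0$. So the $w$-value of $1-\varpi h_1x^2$ is congruent to $w(s_0)+w(s_1)$ modulo $2$.
As $1+4c$ is a non-square modulo $\fp$, the form is anisotropic by Lemma~\ref{local},~1).

In characteristic $p$, one has $v(x_1)=e+pd\,v(x)<0$. So $w(x_1)$ is negative, and it is not in $p\,wM$. The value of $y^p-y$ is
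non-negative or lies in $p\,wM$. Hence $w(x_1+y^p-y)\leqslant w(x_1)<0$, and therefore $w(x_2)<0$. Thus $\lambda x_2/(1+x_2)$ has residue $\lambda$,
and Lemma~\ref{local},~2) applies.
\end{proof}

\begin{proposition}\label{complete}
Let $L|K$ be finite and separable, $R$ be the integral closure of $k[\bm t]$ in $L$, and $\bm\gamma\in k^e$. Then $R\subset B_{\bm\gamma}(L)$.
\end{proposition}

\begin{proof}
Let $\Delta$ be the set of primes of $k$ at which $\varpi$ or $1-\varpi$ has positive value. It contains $\fp$ and $\fp'$. An element of $R$ is integral
over $k[s_1,\dots,s_e]$. By Lemma~\ref{const},~1), its product $x$ with a suitable $\varepsilon\in S\setminus\{0\}$ is integral over
$\cO_\fq[s_1,\dots,s_e]$ for all $\fq\in\Delta$. We show that $C_{\bm\gamma}(x)$ holds in $L$ for such an $x$.

\smallskip
\underline{Case 1}. $\chr(L)=0$. Set $z=1-\varpi h_1x^2$. We may assume $xz\neq0$. Suppose that
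\[
\alpha=(1+4c)\cup(h_1)\cup\dots\cup(h_e)\cup(z)\neq0 .
\]
The Steinberg relation gives $(h_1)\cup(z)=(\varpi)\cup(z)$. So $\alpha$ is a multiple of $(1+4c)\cup(\varpi)$, which is the class of $[c,\varpi)$.
Let $w$ be given by Proposition~\ref{lgp}. It lies above $\fp$ or $\fp'$, so $w(1+4c)=0$ and $w(\varpi)>0$. Therefore
$w(h_1),\dots,w(h_e),w(z)$ form a basis of $wL/2$. If $w(s_i)<0$, then $w(h_i)=2w(s_i)$, which is impossible. So all $w(s_i)\geqslant0$, and hence
$w(x)\geqslant0$. But then $w(z)=0$, a contradiction.

\smallskip
\underline{Case 2}. $\chr(L)=p$. Since $\varpi\notin k^p$, the tuple $\bm\pi$ is a separating transcendence basis of~$L$. Let $w$ be a monomial
valuation. From $s_i=\pi_i/(1+\pi_i)$ and $1-s_i=1/(1+\pi_i)$ we get $w(s_i)\geqslant0$ and $w(h_i)=|w(\pi_i)|$. In particular $w(h_0\cdots h_e)>0$.
If $w(\pi_0)=0$, then $w$ is trivial on $k$. Otherwise $w$ lies above a prime in $\Delta$. In both cases $w(x)\geqslant0$, so $w(x_1)>0$.

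Let $q$ be given by Key Lemma~\ref{key}, applied to $x_1$. By telescoping, $x_1^{q/p}-x_1=y^p-y$ for some $y\in L$. For this $y$ one has
$x_2=x_1^q-x_1$, and so $C_{\bm\gamma}(x)$ holds.
\end{proof}

\subh{C}{Proof of Theorem~\ref{thmX}}

\begin{recipe}\label{recipe}
Write the formula $\Gamma(y)$ of Proposition~\ref{global} as $\exists\,\bm x\,\bigwedge_\mu F_\mu(y,\bm x)=0$, with polynomials $F_\mu$ over $k$.
Let $\Phi$ be the existential sentence over $K$ which asserts, in a field $M\supset K$, that for some $1\leqslant j\leqslant N$ there are
$\bm\gamma$ and $\bm x$ such that:
\begin{itemize}
\item[1)] Each $\gamma_i$ satisfies the formula for $S'$.
\item[2)] Each entry of $\bm x$ lies in $B_{\bm\gamma}(M)$.
\item[3)] Each $F_\mu(u-\rho_j,\bm x)$ lies in $s_1B_{\bm\gamma}(M)+\dots+s_eB_{\bm\gamma}(M)$.
\end{itemize}
\end{recipe}

\noindent\textit{$\Phi$ fails in $K$.} Otherwise $\bm\gamma\in\fm_\fp^{\,e}$, and we can take residues at the valuation $v$ of
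Proposition~\ref{sound}. This solves the equations $F_\mu(\eta_j-\rho_j,\bm x)=0$ in a purely transcendental extension of the infinite field $l=k(\eta_j)$, and
hence in $l$. So $\Gamma(\eta_j-\rho_j)$ holds in $l$. But $n(l,\eta_j-\rho_j)=1$ by Notations/Remarks~\ref{notaK},~5), contradicting Proposition~\ref{global}.

\smallskip\noindent\textit{$\Phi$ holds in every finite separable extension $L\neq K$.} Let $R$ be as in Proposition~\ref{complete}. Write $L=k(\bm t,z)$ with $z\in R$, and let
$g(\bm t,Z)$ be the minimal polynomial of $z$. Let $\delta\in k[\bm t]$ be the product of the discriminants of $f$ and $g$. Then
$R[1/\delta]=k[\bm t,1/\delta,z]$. In particular $u=r(\bm t,z)$ with $r\in k[\bm t,1/\delta][Z]$.

By Hilbert's theorem, choose $\bm\tau\in(k^\times)^e$ such that $\delta(\bm\tau)\neq0$, and $f(\bm\tau,U)$, $g(\bm\tau,Z)$ are irreducible. They define separable
extensions $k'\subsetneq k''$ of $k$. A transitive permutation group of finite degree $>1$ has an element without fixed points. So the Galois closure of $k''|k$
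has a $k'$-automorphism which fixes no $k'$-embedding of $k''$. By Chebotarev's theorem, it is a Frobenius element for a set of primes $\fq$ of $k$ of positive density.
For almost all of these, the coefficients of all our polynomials are $\fq$-integral, $\delta(\bm\tau)$ and the $\tau_i$ are $\fq$-units, and one has modulo $\fq$:
\begin{itemize}
\item[$(\dag)$] $f(\bm\tau,U)$ has a root $\bar u\in\F_\fq$ such that no root $\bar z\in\F_\fq$ of $g(\bm\tau,Z)$ satisfies $r(\bm\tau,\bar z)=\bar u$.
\end{itemize}
By Lemma~\ref{const},~2), for one such $\fq$ there is $\bm\gamma\in(S')^e$ with $\bm\gamma\equiv\bm\tau$ modulo $\fq$. Let $f_1$ be the monic irreducible factor of
$f(\bm\gamma,U)$ over $k$ whose reduction vanishes at $\bar u$. Choose $j$ with $f_1(\eta_j)=0$.

Since $\delta(\bm\gamma)\neq0$, the ring $\overline R=R/(s_1,\dots,s_e)=k[Z]/\big(g(\bm\gamma,Z)\big)$ is a product of fields. Let $l$ be one of them, and let
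$\eta\in l$ be the image of $u$. We claim that $n(l,\eta-\rho_j)\neq1$. Otherwise $f_1(\eta)=0$ and $l=k(\eta)$, by Notations/Remarks~\ref{notaK},~5). As $\bar u$ is a
simple root, $l$ then has a prime above $\fq$ with residue field $\F_\fq$, at which $\eta$ has residue $\bar u$. The residue of the image of $z$ at this prime contradicts~$(\dag)$.

By Proposition~\ref{global}, the equations $F_\mu(u-\rho_j,\bm x)=0$ are solvable in each $l$, hence in $\overline R$. Lift a solution to a tuple $\bm x$ in $R$.
Then $F_\mu(u-\rho_j,\bm x)\in\sum_is_iR$. Since $R\subset B_{\bm\gamma}(L)$, the sentence $\Phi$ holds in $L$.

\smallskip\noindent\textit{Inseparable extensions.} A proper finite extension $L|K$ which contains no proper separable extension of $K$ contains some $y\notin K$ with $y^p\in K$.
Then a fixed $p$-basis of $K$ becomes $p$-dependent in $L$. This is an existential condition which fails in $K$. In characteristic $p$, we take its disjunction with $\Phi$.
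Writing the resulting sentence as a system of equations gives the scheme~$X$. \qed

\begin{proof}[Proof of Corollary~\ref{corroot}]
A monic $g\in K[U]$ has no root iff it is a product of monic non-constant polynomials $g_i$ with $X\big(K[U]/(g_i)\big)\neq\varnothing$ for all $i$.
Indeed, if $g$ has no root, take its irreducible factors. Conversely, a root of $g_i$ would give a point in $X(K)$. For fixed degree this condition is existential.
\end{proof}

\section{Proof of the Main Theorem}

For $K=\F_q$, the sentence ``there are $q$ distinct elements, and $x^q=x$ for all $x$'' is both $\exists\forall$ and $\forall\exists$, and no $\delta_0$ is needed.
So let $K$ be infinite.

\subh{A}{The sentences $\sigma_K$ and $\delta_d$}

We first give a separating transcendence basis $\bm t$ of $K$, and a \textit{universal} formula $\iota$ without parameters, which holds for $\bm t$ in $K$ and has the following property.
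If $\iota(\bm t')$ holds in a field $M$, then $\chr(M)=\chr(K)$, and $\bm t'$ is algebraically independent over the prime field.

In characteristic $p$, take any separating transcendence basis. Let $\iota(\bm t)$ say that $p=0$ and $\bm t$ is $p$-independent. Let $\delta_d$ say that any $d+1$ elements are $p$-dependent.

In characteristic $0$, we use Pfister forms as in \cite{P1}. Let $e=d-1$. After a translation of $\bm t$, the field $K$ embeds in the fraction field of $l[[t_1,\dots,t_e]]$,
for some number field $l\ni\sqrt{-1}$. Let $\ell$ be an odd prime number which splits completely in $l$, and $a\in\Z$ be a non-residue modulo $\ell$. Write $\widetilde M=M[U]/(U^2+1)$, and
let $\iota(\bm t)$ say that $\pf{a,\ell,t_1,\dots,t_e}$ has no non-trivial zero over $\widetilde M$. This holds in $K$ by Lemma~\ref{local},~1). It fails in positive characteristic, since
$\pf{a,\ell}$ has a non-trivial zero over every finite field. It also fails for algebraically dependent $\bm t'$, since then ${\rm cd}_2\,\Q(\sqrt{-1},\bm t')\leqslant e+1$.
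Let $\delta_d$ say that every $(d+2)$-fold Pfister form over $M$ has a non-trivial zero over $\widetilde M$.

In both cases $\delta_d$ is $\forall\exists$. The same arguments show that a finitely generated field $L$ with $\chr(L)=\chr(K)$ satisfies $\delta_d$ iff $\dim(L)\leqslant d$.

Now let $u$ generate $K$ over the field generated by $\bm t$, with irreducible equation $f(\bm t,u)=0$. After clearing denominators, $f$ has integer coefficients, and the scheme $X$ of
Theorem~\ref{thmX} is given by equations $G_\mu(\bm t,u,\bm x)=0$ with integer coefficients. Set
\[
\sigma_K\ \equiv\ \exists\,\bm t\ \exists\,u\ \Big(f(\bm t,u)=0\ \wedge\ \iota(\bm t)\ \wedge\ \forall\,\bm x\ \bigvee_\mu G_\mu(\bm t,u,\bm x)\neq0\Big).
\]
This $\exists\forall$ sentence holds in $K$. If it holds in a field $M$, the witnesses define an embedding $K\hookrightarrow M$ for which $X(M)=\varnothing$.
So $M$ contains no proper finite extension of $K$. If moreover $M$ is finitely generated and satisfies $\delta_d$, then $M|K$ is algebraic, hence $M=K$. This proves~1).

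\subh{B}{Global fields}

Let $K$ be a number field. Then $\bm t$ is empty, and any two roots of $f$ in $K$ differ by an automorphism of $K$. So we may replace $\sigma_K$ by
\[
\iota\ \wedge\ \exists\,u\,\big(f(u)=0\big)\ \wedge\ \forall\,u\ \forall\,\bm x\ \Big(f(u)\neq0\ \vee\ \bigvee_\mu G_\mu(u,\bm x)\neq0\Big),
\]
whose conjunction with $\delta_1$ is $\forall\exists$.

Let $K$ be a global function field of characteristic $p$. It suffices to find a $\forall\exists$ sentence, true in $K$, which together with $p=0$ and $\delta_1$ has only finitely many
finitely generated models $L$. Indeed, a finite $L$ is then excluded by an existential sentence. A global $L\not\cong K$ is excluded by $\neg\sigma_L$, which is $\forall\exists$ and holds in $K$.
So we have to bound the order of the constant field of $L$, and the genus of $L$.

For the constant field, take an absolutely irreducible plane curve over $\F_p$ whose geometric genus exceeds the genus of $K$. It has finitely many $K$-points, and a universal sentence bounds their number.
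By the Weil bound, this sentence fails in every field containing a large finite field.

For the genus, let $[a,b)_p$ be the cyclic algebra given by $i^p-i=a$, $j^p=b$, $ji=(i+1)j$. Let $L$ be a global field of characteristic $p$, $A=[a_0,b_0)_p$, $y\in L^\times$, and $0\neq\omega\in\Omega_L^1$.
Let $\Pi(A,y,\omega)$ assert that there are $a,g_1,g_2\in L$ and $b_1,b_2\in L^\times$ such that, with $T_i=T\big([a,b_i)_p\big)$ for $i=1,2$,
\begin{gather*}
A\cong[a,b_1b_2)_p,\qquad\omega=g_i\,{\rm d}b_i/b_i,\qquad a,b_i\in T_i,\\
1\in b_1y^{-p}\,T_1+g_1T_1,\qquad 1\in y\,T_2+g_2T_2 .
\end{gather*}

\smallskip\noindent
a) \textit{If $\omega$ has a pole $\fq_0$, then $\Pi(A,y,\omega)$ holds for all $A$ and $y$.}
By the Hasse--Brauer--Noether theorem, the class of $A$ is a sum $\beta_1+\beta_2$ of $p$-torsion classes such that, away from $\fq_0$, the class $\beta_1$ is ramified only at zeros of $y$, and $\beta_2$ at no
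zero of $y$. Choose $a\notin L^p$ such that $U^p-U-a$ has irreducible reduction at all primes where $\beta_1$ or $\beta_2$ is ramified. Then $\beta_i$ is the class of some $[a,b_i)_p$. We can arrange
$0<v_\fq(b_i)<p$ at its ramified primes $\fq$, and we take $b_i=a$ if $\beta_i=0$. Then ${\rm d}b_i\neq0$, which determines $g_i$. If $\beta_i$ is ramified at $\fq_0$, then $v_{\fq_0}(g_i)\leqslant0$. At its other ramified
primes, $b_1y^{-p}$, respectively $y$, has value $\leqslant0$. Now apply Theorem~\ref{traces}.

\smallskip\noindent
b) \textit{If $\omega$ is holomorphic, $y$ has a single zero $\fq_1$, and $A$ is ramified at $\fq_1$, then $\Pi(A,y,\omega)$ fails.}
Suppose that it holds. At a prime $\fq$ where $[a,b_i)_p$ is ramified, $a$ and $b_i$ are integral. So $v_\fq(b_i)$ is positive and prime to $p$. Then ${\rm d}b_i/b_i$ has a pole at $\fq$, and hence $v_\fq(g_i)>0$.
The last two conditions now show that $[a,b_1)_p$ is ramified at most at $\fq_1$, thus is split, and that $[a,b_2)_p$ is unramified at $\fq_1$. So $A$ is unramified at $\fq_1$, a contradiction.

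\smallskip
Let $m$ be the (finite) number of holomorphic differentials of $K$. Consider the sentence:
\begin{quote}
For all $A=[a_0,b_0)_p$, all $y\neq0$, all $x$, and all distinct non-zero $f_1,\dots,f_m$, either $x$ is a $p$-th power, or $\Pi(A,y,f_\nu\,{\rm d}x)$ holds for some $\nu$.
\end{quote}
It is $\forall\exists$, because for $x\notin L^p$ the derivative ${\rm d}b/{\rm d}x$ is read off from the expansion $b=\sum_{i<p}z_i^px^i$. It holds in $K$ by~a). Every $L$ has $A$ and $y$ as in~b). So the
sentence fails if $L$ has more than $m$ holomorphic differentials. This bounds the genus, and proves~2).

\subh{C}{Optimality}

An infinite field $M$ is existentially closed in $M(t)$, as one sees by specializing $t$. Hence $\exists\forall$ sentences pass from $M$ to $M(t)$, and $\forall\exists$ sentences pass from $M(t)$ to $M$.
So an $\exists\forall$ sentence true in $K$ holds in $K(t)\not\cong K$. If $K=K_0(t)$ with $K_0$ infinite, then a $\forall\exists$ sentence true in $K$ holds in $K_0\not\cong K$. For a disjunction, apply this to a
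disjunct which is true in $K$. This proves~3). \qed

\end{document}
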